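\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
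\newcommand{\II}{\mathrm{II}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title{Unstable Ricci-flat singular spaces with generic holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact Ricci-flat spaces with holonomy $\SO(n)$ in every dimension
$n\geq 4$. They have conical singularities along a set of codimension two, and all
cone angles are smaller than $2\pi$. In dimension four the space is the sphere and
the singular set is a smooth surface. In every even dimension we obtain examples
which are unstable. They are limits of metrics with positive scalar curvature and
the same cone angles, and they are backward limits of non-trivial ancient Ricci
de Turck flows. The corresponding questions for smooth manifolds remain open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Two questions about compact Ricci-flat manifolds have been open for decades. The
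first asks whether there is one with generic holonomy $\SO(n)$, see \cite{Besse}.
The second asks whether there is an unstable one. Its linearized form is known as
the positive mass problem, see \cite[\S 2]{SS}. The questions are linked, because
a parallel spinor forces stability by Dai, Wang and Wei \cite{DWW}. The second
question governs the Ricci flow near its fixed points. By the work of Sesum
\cite{Sesum} and of Haslhofer and M\"uller \cite{HM}, a compact Ricci-flat metric is
dynamically stable exactly if it is a local maximum of Perelman's functional $\lambda$.
\medskip

Vertman \cite{Ver} developed a Ricci de Turck flow that preserves conical and edge
singularities. Kr\"oncke and Vertman \cite{KV} proved stability of this flow near
Ricci-flat metrics with isolated conical singularities, assuming linear stability,
integrability and a spectral condition on the cones. Both questions above make sense
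for singular spaces, where the second one asks whether such a stability hypothesis
can ever fail. The compact examples known to us do not answer them. They are flat,
or quotients of manifolds with special holonomy, or K\"ahler, like the conifolds of
Hein and Sun \cite{HeSu} and the edge metrics of Brendle \cite{Bre} and of Jeffres,
Mazzeo and Rubinstein \cite{JMR}.
\medskip

Here we answer both questions affirmatively for spaces with conical singularities in
codimension two. We start from a symmetric Ricci-flat orbifold with two families of
edges. We increase the cone angle along one family and decrease it along the other,
so that the Einstein constant stays zero. The edges are placed so that no special
holonomy survives.
\medskip

Several ingredients have a history. Deformations of cone angles were studied by
Hodgson and Kerckhoff \cite{HK} for hyperbolic three-manifolds, and infinitesimally
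for the Einstein equation by Montcouquiol \cite{Mon} and by Mazzeo and Montcouquiol
\cite{MM}. Atiyah and LeBrun \cite{AL} studied Einstein edge metrics in dimension
four. Our formula for the change of the Einstein constant is a Schl\"afli formula in
the spirit of Regge \cite{Regge} and of Rivin and Schlenker \cite{RS}. The idea of
breaking special holonomy by combining pieces that belong to incompatible complex
structures goes back to Page. For Eguchi--Hanson pieces, Brendle and Kapouleas
\cite{BK} found an obstruction to it.

\subsection{Edge singularities}

\begin{defn}\label{edge-def}
Let $M^n$ be a closed manifold and $\Sigma=\Sigma_1\cup\dots\cup\Sigma_N$ a union of
closed submanifolds of codimension two with normal crossings. A smooth metric $g$ on
$M\setminus\Sigma$ has \emph{edge singularities} with cone angle $2\pi\beta_a$ along
$\Sigma_a$ if the following holds for some $\gamma>0$. Let $p$ lie on exactly the edges
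$\Sigma_1,\dots,\Sigma_m$, after relabelling. Then there are continuous cylindrical
coordinates $(x_1,\theta_1,\dots,x_m,\theta_m,y)$ centred at $p$ and smooth off
$\Sigma$, with $\Sigma_a=\{x_a=0\}$ and $\theta_a\in\R/2\pi\Z$, such that for $j=0,1,2$
\[
|\nabla^j(g-g_\beta)|_{g_\beta}=O\big(d^\gamma (\min\nolimits_a x_a)^{-j}\big),\qquad
g_\beta=\sum_{a=1}^m\big(dx_a^2+\beta_a^2x_a^2\,d\theta_a^2\big)+|dy|^2 .
\]
Here $d$ is the distance to $p$ and $\nabla$ is the connection of $g_\beta$.
\end{defn}

Curvature and holonomy always refer to the regular part $M\setminus\Sigma$, and
holonomy means restricted holonomy. As in \cite{KV}, a Ricci-flat metric is
\emph{linearly stable} if its Lichnerowicz Laplacian
$\Delta_L=\nabla^*\nabla-2\mathring R$ is non-negative on symmetric $2$-tensors with
compact support in $M\setminus\Sigma$. We set
\[
\lambda(g)=\inf\Big\{\int \big(4|\nabla f|^2+\scal f^2\big)\,dV \ \Big|\
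f\in C_0^\infty(M\setminus\Sigma),\ \int f^2\,dV=1\Big\}.
\]

\subsection{Statement of the main results}

\begin{thm}\label{main-4}
The sphere $S^4$ contains two disjoint embedded surfaces, diffeomorphic to
$\#_5\mathbb{RP}^2$ and $\#_7\mathbb{RP}^2$, with the following property. For every
small $s>0$ there is a Ricci-flat metric on $S^4$ with holonomy $\SO(4)$ and with edge
singularities along these surfaces, of cone angles $\pi(1+s)$ and $\pi(1+O(s))$.
\end{thm}

\begin{thm}\label{main-even}
Let $n\geq4$ be even. There is a manifold homeomorphic to $S^n$ which carries, for every
small $s>0$, a Ricci-flat metric with holonomy $\SO(n)$ and with edge singularities of
cone angles $\pi(1+O(s))$. These metrics are not linearly stable.
\end{thm}

All tangent cones of these spaces are flat, so the instability is a global effect. It
also appears at the non-linear level.

\begin{thm}\label{main-unstable}
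Let $g$ be one of the metrics in Theorem \ref{main-4} or Theorem \ref{main-even}.
\begin{enumerate}
\item[(i)] There is a smooth curve $g^u$ of metrics with the same cone angles and
$g^0=g$, such that $\lambda(g^u)=au^2+O(u^3)$ with $a>0$. Moreover $g$ is a uniform
limit of metrics with the same cone angles and positive scalar curvature.
\item[(ii)] There is an ancient Ricci de Turck flow
\[
\partial_tg(t)=-2\Ric(g(t))+\cL_{W(t)}g(t),\qquad t\in(-\infty,0],
\]
of metrics with the same cone angles, which is not Ricci-flat and converges to $g$
exponentially as $t\to-\infty$. Here $W$ is the linearized de Turck field of
\eqref{flow}.
\end{enumerate}
\end{thm}

To reach odd dimensions we allow the singular set to have corners.

\begin{thm}\label{main-cube}
For every $n\geq4$ the cube $[-1,1]^n$ carries H\"older continuous Ricci-flat metrics
with holonomy $\SO(n)$, smooth away from the faces of codimension two, with totally
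geodesic facets and constant dihedral angles arbitrarily close to $\pi/2$. Their
doubles are Ricci-flat metrics on $S^n$ with holonomy $\SO(n)$, with flat tangent cones,
and with cone angles close to $\pi$ along the $(n-2)$-skeleton of the cube.
\end{thm}

The bound $n\geq4$ is sharp, since in lower dimensions Ricci-flat metrics are flat.
\medskip

These results have the following limits. Ricci-flatness imposes one equation on the
cone angles, and we need their continuous variation to solve it. Hence we obtain no
smooth examples, no orbifolds, and no examples whose singularities are isolated. We
prove the asymptotics of Definition \ref{edge-def}, but no full expansion at the edges.
The field $W$ may be unbounded near $\Sigma$, and we do not integrate it to a Ricci flow.
\medskip

The paper has the following structure. Function spaces and linear estimates are in
\S\ref{spaces}. In \S\ref{ansatz} we parametrize metrics with given cone angles and
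prove two integral identities for them. The Ricci-flat metrics are constructed in
\S\ref{deformation}, and a criterion for their instability is given in
\S\ref{instability}. We apply this to a K3 surface in \S\ref{K3} and to flat tori in
\S\ref{flat}, which proves Theorems \ref{main-4}--\ref{main-unstable}. Theorem
\ref{main-cube} is proved in \S\ref{cube}.

\section{H\"older spaces and mapping properties of the heat operator}\label{spaces}

In \S\S\ref{spaces}--\ref{instability}, $(X^n,g_0)$ is a smooth closed Ricci-flat manifold
with $n\geq4$ and $\Delta_L\geq0$. Let $\iota_1,\dots,\iota_N$ be commuting isometric
involutions whose fixed sets $\Sigma_a$ have codimension two. Let $G_0$ be the group they
generate. We write $r_a$ for the distance to $\Sigma_a$ and put
\[
\Sigma=\bigcup\Sigma_a,\qquad r=\min r_a,\qquad V_a=r_a\nabla r_a,\qquad \chi_a=\chi(r_a).
\]
Here $\chi$ is a cutoff function, equal to $1$ on $[0,r_0]$ and supported in $[0,2r_0)$,
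for a small $r_0$.

We assume that $X$ is covered by \emph{adapted charts}. Such a chart has coordinates
$(z_1,\dots,z_m,y)$ in a product of balls about the origin in $(\R^2)^m\times\R^{n-2m}$.
After relabelling it meets only the supports of $\chi_1,\dots,\chi_m$. For $a\leq m$ we
require that $r_a=|z_a|$, that $V_a=z_a\cdot\partial_{z_a}$, and that $\iota_a$ acts by
$z_a\mapsto-z_a$. If the $\Sigma_a$ are disjoint, Fermi coordinates have these properties.
For the tori of \S\ref{flat}, linear coordinates have them.

We also use the cutoffs $\eta_\varepsilon=\prod_a\eta(r_a/\varepsilon)$, where $\eta=0$ on
$[0,\frac12]$ and $\eta=1$ on $[1,\infty)$.
\medskip

Fix $\gamma=n/(n+1)$ and $\alpha=1/2$. For $p\notin\Sigma$ let $B_p$ be the ball about $p$
whose radius is a small fixed multiple of $r(p)$. H\"older norms on $B_p$ are scaled, so
that a derivative of order $j$ is multiplied by $r(p)^j$. We set
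$\|f\|_{j,\nu}=\sup_p r(p)^{-\nu}\|f\|_{C^{j,\alpha}(B_p)}$.

\begin{defn}
$\cH$ and $\cF$ are the Banach spaces of $G_0$-invariant symmetric $2$-tensors on
$X\setminus\Sigma$ with the norms
\[
\|h\|_{\cH}=\sup|h|+\|\nabla h\|_{1,\gamma-1},\qquad \|f\|_{\cF}=\|f\|_{0,\gamma-2}.
\]
The same letters are used for functions and other tensors.
\end{defn}

Integration along paths gives $\cH\subset C^\gamma(X)$. Since $\Sigma$ has codimension two,
\begin{equation}\label{volume}
\int_{B(x,\rho)}r^{\gamma-2}\,dV\leq C\rho^n\max\{\rho,r(x)\}^{\gamma-2}.
\end{equation}
In particular $\cF\subset L^1$. Testing against $\eta_\varepsilon$ times a smooth tensor
shows that the first two distributional derivatives of $h\in\cH$ are its pointwise
derivatives.

\begin{prop}\label{linear}
Let $P$ be the Lichnerowicz Laplacian of $g_0$, or its non-negative Laplacian on functions.
\begin{enumerate}
\item[(i)] For $z\in\mathbb C$, the kernel of $P-z:\cH\to\cF$ consists of smooth sections,
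and the image is the $L^2$-orthogonal complement of the kernel.
\item[(ii)] The operator $-P$ with domain $\cH$ is sectorial in $\cF$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Elements of the kernel are distributional solutions, hence smooth. Let $f\in\cF$ be
orthogonal to the kernel, and let $u$ be the Green operator applied to $f$. The Green
kernel and its gradient are $O(d^{2-n})$ and $O(d^{1-n})$. Summing \eqref{volume} over
dyadic radii gives
\[
|u|\leq C\|f\|_\cF,\qquad |\nabla u|\leq Cr^{\gamma-1}\|f\|_\cF .
\]
The interior Schauder estimate for $u-u(p)$ on $2B_p$ then gives
$\|u\|_\cH\leq C\|f\|_\cF$.

(ii) By (i) and the characterization of analytic semigroups in
\cite[Proposition 2.1.9]{Lun}, it suffices to show
\[
\|e^{-tP}f\|_\cF+t\|Pe^{-tP}f\|_\cF\leq C\|f\|_\cF,\qquad 0<t\leq1 .
\]
Let $\|f\|_\cF=1$, fix $p$ and put $\rho=r(p)$. If $\sqrt t\geq\rho$, the Gaussian bounds
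for the heat kernel and \eqref{volume} give
$|\nabla^je^{-tP}f|\leq Ct^{-j/2}\rho^{\gamma-2}$ on $B_p$ for $j\leq3$. This is the
required bound.

If $\sqrt t<\rho$, write $f=f_1+f_2$ with $f_1$ supported in $3B_p$ and $f_2=0$ on $2B_p$.
For $f_1$ we use that $e^{-tP}$ and $tPe^{-tP}$ are uniformly bounded on $C^0(X)$ and on
$C^\alpha(X)$. For $f_2$ the Gaussian factor gives
$|\nabla^je^{-tP}f_2|\leq C\rho^{\gamma-2-j}$ on $B_p$ for $j\leq3$.
\end{proof}

\section{Metrics with prescribed cone angles}\label{ansatz}

For small $(c,h)\in\R^N\times\cH$ we put $g'=g_0+h$ and define
\begin{equation}\label{Phi}
g=\Phi(c,h)=g'+\sum_a c_a\chi_a\,\frac{g'(V_a,\cdot)\otimes g'(V_a,\cdot)}{g'(V_a,V_a)},
\qquad \beta_a=(1+c_a)^{-1/2}.
\end{equation}
Thus we stretch $g'$ in the radial directions, as measured by $g'$ itself. This keeps the
cone angles exactly constant, although the conformal structure of $g'$ on the normal
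planes is unknown. It allows us to do all linear analysis on the smooth manifold $(X,g_0)$.

\begin{lem}\label{curvature}
The metric $g=\Phi(c,h)$ has edge singularities with cone angle $2\pi\beta_a$ along
$\Sigma_a$. The map $(c,h)\mapsto\Rm(g)\in\cF$ is analytic near $(0,0)$.
\end{lem}

\begin{proof}
We work in an adapted chart and divide matrices into the blocks $z_1,\dots,z_m,y$. Since
$g'$ is continuous and $\iota_a$-invariant, the entries which couple $z_a$ to the other
coordinates vanish on $\Sigma_a$.

Suppose for a moment that $g'$ is constant and block diagonal and that the $\chi_a$ are
constant. Then the $a$-th summand in \eqref{Phi} is $c_a\chi_a\,d\rho_a^2$, where $\rho_a$
is the $g'$-length of $z_a$. So $g$ is the product of the flat cones
$(1+c_a\chi_a)d\rho_a^2+\rho_a^2d\theta_a^2$ with a Euclidean space. The first claim
follows by freezing the coefficients at a point of $\Sigma$, since $g'\in C^\gamma$ and
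$\nabla^jg'=O(r^{\gamma-j})$ for $j=1,2$.

For the second claim we allow $(c,h)$ to be complex. Fix $p\notin\Sigma$ and let $\hat g'$
be the block diagonal part of $g'(p)$. Let $\hat g$ be given by \eqref{Phi} with $\hat g'$
and $\chi_a(p)$ in place of $g'$ and $\chi_a$. It is flat, also for complex parameters by
analytic continuation. All estimates below hold in $C^\alpha(B_p)$. The difference
$E=g'-\hat g'$ satisfies
\begin{equation}\label{E}
\partial^jE=O(r^{\gamma-j})\ \text{ for } j=1,2,\qquad
\text{the $z_a$-rows of $E$ are } O(r_a^\gamma).
\end{equation}
The difference $E=g-\hat g$ satisfies \eqref{E} as well. Indeed, the $a$-th summand of
\eqref{Phi} is an analytic function of $\chi_a$, of $z_a/|z_a|$ and of the $z_a$-rows of
$g'$ alone. For $b\neq a$, its $z_b$-rows contain as a factor the entries of $g'$ which
couple $z_a$ and $z_b$.

Since $\hat g$ is block diagonal, the $z_a$-rows of
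$g^{-1}-\hat g^{-1}=-\hat g^{-1}(g-\hat g)g^{-1}$ are $O(r_a^\gamma)$ too. The Christoffel
symbols of $\hat g$ vanish unless all indices lie in one block $z_a$, and then they are
$O(r_a^{-1})$. Hence
\begin{equation}\label{christoffel}
\Gamma^l_{ij}(g)=\Gamma^l_{ij}(\hat g)+O(r^{\gamma-1}).
\end{equation}
The curvature tensor is a linear expression in $\partial^2g$ plus terms of the form
$g^{lm}\Gamma_{l,ij}\Gamma_{m,pq}$. Subtracting $\Rm(\hat g)=0$, we find
\[
\Rm(g)=O(r^{\gamma-2})+\sum_{a,b}O(r_a^\gamma\, r_a^{-1}r_b^{-1})=O(r^{\gamma-2}).
\]
So $\Rm(g)$ is bounded in $\cF$ on a complex neighbourhood of $(0,0)$. Its value at each
point is holomorphic in $(c,h)$. By the Cauchy formula it is holomorphic with values in
$\cF$.
\end{proof}

Differentiating \eqref{Phi} in an adapted chart, we obtain for any vector field $Z$
\begin{equation}\label{lie}
|\cL_Zg-\cL_Zg_0|\leq C\,\|(c,h)\|\,
\Big(|\nabla Z|+r^{\gamma-1}|Z|+\sum_a r_a^{-1}|Z^{z_a}|\Big).
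\end{equation}
If $Z$ is $G_0$-invariant, its component $Z^{z_a}$ is odd in $z_a$.

Let $\Ein=\Ric-\frac12\scal g$, and let $S(c,h)=\int_{X\setminus\Sigma}\scal\,dV$ be the
total scalar curvature of the regular part of $\Phi(c,h)$. It is analytic by Lemma
\ref{curvature}.

\begin{lem}\label{schlaefli}
Along a smooth curve in the parameters $(c,h)$,
\[
\dot S=-\int\langle\Ein(g),\dot g\rangle\,dV_g+4\pi\sum_a\dot\beta_a\Area_g(\Sigma_a).
\]
\end{lem}

\begin{proof}
With $Y=\dvg\dot g-d\tr\dot g$ we have the pointwise identity
\begin{equation}\label{pointwise}
(\scal\,dV)^{\cdot}=\big(\dvg Y-\langle\Ein,\dot g\rangle\big)\,dV .
\end{equation}
The left side and the last term are integrable. So it suffices to show
\begin{equation}\label{flux}
-\lim_{\varepsilon\to0}\int\langle Y,d\eta_\varepsilon\rangle\,dV
=4\pi\sum_a\dot\beta_a\Area_g(\Sigma_a).
\end{equation}
Since $|\dot g|+r|\nabla\dot g|\leq C$, we have
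$|Y|+|d\eta_\varepsilon|\leq C/\varepsilon$ on the support of $d\eta_\varepsilon$. Hence the
region where two of the $r_a$ are smaller than $\rho$ contributes $O(\rho^2)$, uniformly in
$\varepsilon$. It is therefore enough to consider points that lie on a single $\Sigma_a$.

Dilate by $1/\varepsilon$ about such a point. The family of metrics and its derivative
converge in $C^1_{\rm loc}$ off the edge. The limit is the product of a family of flat
cones of angle $2\pi\beta_a$ with a family of constant metrics on $\R^{n-2}$. The second
factor does not contribute to $Y$. In the first factor, smooth the cones inside a small
disc. By the Gauss--Bonnet theorem the total scalar curvature is then $4\pi(1-\beta_a)$.
Since $\Ein=0$ in dimension two, \eqref{pointwise} shows that the outward flux of $Y$
through every circle about the tip is $-4\pi\dot\beta_a$. Integration over $\Sigma_a$ gives
\eqref{flux}.
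\end{proof}

The next lemma says that the Bianchi identity holds across the edges.

\begin{lem}\label{bianchi}
Let $(c,h)$ be small and let $h$ be smooth off $\Sigma$. Then for every smooth
$G_0$-invariant vector field $Z$ on $X$,
\[
\int\langle\Ein(g),\cL_Zg\rangle\,dV_g=0 .
\]
\end{lem}

\begin{proof}
Suppose first that $h$ is smooth on $X$. The flow $\phi_u$ of $Z$ preserves each
$\Sigma_a$. The family $\phi_u^*g$ has constant cone angles and satisfies
$|\dot g|+r|\nabla\dot g|\leq C$. Near a point on a single edge, its components are smooth
functions of $u$ and of the cylindrical coordinates up to $r_a=0$. So the proof of
\eqref{flux} applies, with $\dot\beta_a=0$.

The left side of \eqref{pointwise} is now $\dvg(\scal\cdot Z)\,dV$. Its integral against
$\eta_\varepsilon$ tends to zero, because $\scal$ is integrable and $Z(\eta_\varepsilon)$ is
bounded with shrinking support. This proves the claim for smooth $h$.

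In general let $\tilde h_\varepsilon$ be a $G_0$-invariant mollification of $h\in C^\gamma$
at scale $\varepsilon$. Then $|\tilde h_\varepsilon-h|\leq C\varepsilon^\gamma\|h\|_\cH$ and
$|\nabla^j\tilde h_\varepsilon|\leq C_j\varepsilon^{\gamma-j}\|h\|_\cH$ for $j\geq1$. Hence
\begin{equation}\label{approx}
h_\varepsilon=\eta_\varepsilon h+(1-\eta_\varepsilon)\tilde h_\varepsilon
\end{equation}
is smooth on $X$, equals $h$ where $r\geq\varepsilon$, and satisfies
$\|h_\varepsilon\|_\cH\leq C\|h\|_\cH$. By Lemma \ref{curvature} and \eqref{lie}, the
integrands for $h_\varepsilon$ are uniformly $O(r^{2\gamma-3})$. This is integrable since
$\gamma>\frac12$, so dominated convergence applies.
\end{proof}

\section{Ricci-flat deformations of the cone angles}\label{deformation}

Let $G\supset G_0$ be a finite group of isometries of $g_0$ which permutes the $\Sigma_a$
with exactly two orbits $I_+$ and $I_-$. Put $A_\pm=\sum_{a\in I_\pm}\Area_{g_0}(\Sigma_a)$.
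We call $(X,g_0,G)$ \emph{rigid} if every $G$-invariant element of $\ker\Delta_L$ is a
multiple of $g_0$, and every $G$-invariant parallel vector field vanishes.

We write $\cB h=-\dvg h+\frac12d\tr h$ for the Bianchi operator and $\delta^*$ for the
symmetrized covariant derivative. Both are always taken with respect to $g_0$. The
linearization of $\Ric$ at $g_0$ is $\frac12\Delta_L-\delta^*\cB$, see \cite[1.174]{Besse}.

\begin{thm}\label{existence}
Let $(X,g_0,G)$ be rigid. There is an analytic curve $(c(s),h_s)$ through $(0,0)$ such
that $g_s=\Phi(c(s),h_s)$ is $G$-invariant, smooth off $\Sigma$ and Ricci-flat, with
$\cB h_s=0$ and
\[
\beta_a=1+s\quad(a\in I_+),\qquad \beta_a=1-\frac{A_+}{A_-}\,s+O(s^2)\quad(a\in I_-).
\]
\end{thm}

\begin{proof}
\emph{Step 1: the gauged equation.} Let $c_a=c_\pm$ for $a\in I_\pm$. We look for a
$G$-invariant $h\in\cH$ with $\int\tr_{g_0}h\,dV_{g_0}=0$ and a number $\Lambda$ such that
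\begin{equation}\label{gauged}
\Ric(g)+\delta^*\cB h=\Lambda g,\qquad g=\Phi(c,h).
\end{equation}
By Lemma \ref{curvature} this is an analytic equation with values in the $G$-invariant part
of $\cF$. Its linearization at $0$ in $(h,\Lambda)$ is $\frac12\Delta_Lh-\Lambda g_0$. This is
an isomorphism by Proposition \ref{linear} and rigidity. We obtain solutions $h$ and
$\Lambda$ which depend analytically on small $(c_+,c_-)$. The equation is elliptic for small
$(c,h)$, so $h$ is smooth off $\Sigma$.
\medskip

\emph{Step 2: the gauge term vanishes.} Put $W=\cB h$, $q=n+1$ and $q'=(n+1)/n$. Since
$\nabla W=O(r^{\gamma-2})$ and $(2-\gamma)q'<2$, the form $W$ lies in the Sobolev space
$H^{1,q'}(X)$. For $G$-invariant vector fields $Z$ define
\[
b_g(Z)=\int\big\langle\delta^*W-\tfrac12\tr_g(\delta^*W)\,g,\ \cL_Zg\big\rangle_g\,dV_g .
\]
By \eqref{gauged}, the first entry of this product is $-\Ein(g)$ plus a constant multiple
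of $g$. For smooth $Z$ we have $\int\tr_g\cL_Zg\,dV_g=0$ by the divergence theorem. So Lemma
\ref{bianchi} gives $b_g(Z)=0$.

We compare $b_g$ with $b_{g_0}$ by means of \eqref{lie}. We have $H^{1,q}\subset L^\infty$
and $r^{\gamma-1}\in L^q$. Moreover $Z^{z_a}$ has mean zero on each circle $|z_a|={\rm const}$,
so the Poincar\'e inequality on these circles gives
$\|r_a^{-1}Z^{z_a}\|_{L^q}\leq C\|Z\|_{H^{1,q}}$. Hence
\[
|b_{g_0}(Z)|=|b_g(Z)-b_{g_0}(Z)|\leq C\,\|(c,h)\|\,\|W\|_{H^{1,q'}}\|Z\|_{H^{1,q}} .
\]
Since $g_0$ is Ricci-flat, integration by parts gives
$b_{g_0}(Z)=\int\langle\nabla W,\nabla Z\rangle\,dV_{g_0}$. By rigidity and the $L^p$ theory
on closed manifolds, $\nabla^*\nabla:H^{1,q'}\to H^{-1,q'}$ is an isomorphism on
$G$-invariant sections. Therefore $\|W\|_{H^{1,q'}}\leq C\|(c,h)\|\,\|W\|_{H^{1,q'}}$. For
small $c$ this forces $W=0$, and so $\Ric(g)=\Lambda g$.
\medskip

\emph{Step 3: the Einstein constant.} Now $S=n\Lambda\Vol(g)$. Lemma \ref{schlaefli} at
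$(0,0)$ gives
\[
n\Vol(g_0)\,\dot\Lambda=4\pi\big(A_+\dot\beta_++A_-\dot\beta_-\big).
\]
By the implicit function theorem, the set $\{\Lambda=0\}$ is an analytic curve with the
stated tangent.
\end{proof}

\section{Instability and ancient Ricci de Turck flows}\label{instability}

Let $g_s$ be as in Theorem \ref{existence}, and let dots denote $s$-derivatives at $s=0$.
In this section we assume that there is a smooth family $\bar g_u$ of smooth
$G_0$-invariant Ricci-flat metrics on $X$ with $\bar g_0=g_0$, such that
$k_0=\partial_u\bar g_u|_{u=0}$ is trace-free and divergence-free and
\begin{equation}\label{area}
\mathcal A(u):=4\pi\sum_a\dot\beta_a\Area_{\bar g_u}(\Sigma_a)=a_0u^2+O(u^3),\qquad a_0>0 .
\end{equation}
The $\bar g_u$ need not be $G$-invariant. The metrics
$g_{s,u}=\Phi(c(s),h_s+\bar g_u-g_0)$ have the same cone angles as $g_s$. Let $S(s,u)$ be
their total scalar curvature. Since $g_{0,u}=\bar g_u$ and $g_{s,0}=g_s$ are Ricci-flat,
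Lemma \ref{schlaefli} gives
\begin{equation}\label{Su}
\partial_sS(0,u)=\mathcal A(u),\qquad\partial_uS(s,0)=0 .
\end{equation}

\begin{prop}\label{lambda}
For small $s>0$ we have $\lambda(g_{s,u})=au^2+O(u^3)$ with $a>0$. Moreover $g_s$ is a
uniform limit of $G_0$-invariant metrics with the same cone angles and positive scalar
curvature.
\end{prop}

\begin{proof}
For $g=\Phi(c,h)$, the Laplacian $\Delta_g:\cH\to\cF$ on functions depends analytically on
$(c,h)$. By Proposition \ref{linear} and the implicit function theorem, the equation
\[
4\Delta_gw+\scal\cdot w=\lambda w,\qquad\int w\,dV_{g_0}=\Vol(g_0),
\]
has an analytic solution $(w,\lambda)\in\cH\times\R$ near $(1,0)$. Since $w>0$, every
$f\in C_0^\infty(X\setminus\Sigma)$ satisfies
\[
\int\big(4|\nabla f|^2+\scal f^2\big)\,dV=\lambda\int f^2\,dV+4\int w^2|\nabla(f/w)|^2\,dV .
\]
Taking for $f/w$ logarithmic cutoffs around $\Sigma$, we see that $\lambda=\lambda(g)$.

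At a Ricci-flat metric we have $w=1$ and $\lambda=0$. Differentiating the identity
$\lambda\int w\,dV=\int\scal\cdot w\,dV$ there shows that $d\lambda=dS/\Vol$. Put
$\ell(s,u)=\lambda(g_{s,u})$. By \eqref{Su},
\[
\ell(s,0)=\partial_u\ell(s,0)=0,\qquad \ell(0,u)=0,\qquad
\partial_s\ell(0,u)=\mathcal A(u)/\Vol(\bar g_u).
\]
Hence $\partial_u^2\ell(s,0)=2a_0s/\Vol(g_0)+O(s^2)$, which is positive for small $s>0$.

The scalar curvature of $w^{4/(n-1)}g$ is a positive multiple of
$\lambda+\frac4{n-1}|\nabla\log w|^2$. This metric has the same cone angles as $g$, because
\eqref{Phi} is homogeneous in $g'$. Taking $g=g_{s,u}$ and letting $u\to0$ proves the last
claim.
\end{proof}

We now fix the cone angles $c=c(s)$ and consider the flow
\begin{equation}\label{flow}
\partial_tg=-2\Ric(g)+\cL_Wg,\qquad g=\Phi(c,h(t)),\qquad W=-(\cB h)^\sharp .
\end{equation}
Here $\sharp$ is taken with respect to $g_0$. Thus $W$ is the linearization of the
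de Turck vector field of $g_0+h$ with reference metric $g_0$. By Theorem \ref{existence},
$h_s$ is a stationary solution.

\begin{prop}\label{ancient}
For small $s>0$, the flow \eqref{flow} has a solution on $(-\infty,0]$ which is not
Ricci-flat, and for which $h(t)\to h_s$ exponentially in $\cH$ as $t\to-\infty$.
\end{prop}

\begin{proof}
The derivative $J=D_h\Phi$ is a bundle endomorphism close to the identity. So \eqref{flow}
reads $\partial_th=\mathcal N(c,h)$ with $\mathcal N=J^{-1}(-2\Ric(g)+\cL_Wg)$. This is an
analytic map into $\cF$. Let $\cR_s:\cH\to\cF$ be the derivative of
$h\mapsto\Ric(\Phi(c(s),h))$ at $h_s$. The linearization of $\mathcal N$ at $h_s$ is
\[
T_sv=J_s^{-1}\big(-2\cR_sv-\cL_{(\cB v)^\sharp}g_s\big).
\]
The family $T_s:\cH\to\cF$ is analytic and $T_0=-\Delta_L$. By Proposition \ref{linear},
$T_s$ is sectorial for small $s$.
\medskip

\emph{Step 1: an unstable eigenvalue.} Let $\cK=\ker\Delta_L\subset\cH$ and let $\Pi$ be the
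$L^2$-projection onto $\cK$. Elements of $\cK$ are divergence-free with constant trace. So
$\cK=\R g_0\oplus\cK_0$ with $\cK_0$ trace-free. Moreover $\cB$ and $\cR_0$ vanish on $\cK$,
and $\Pi\cR_0=0$. It follows that $\dot T=-2\dot\cR$ on $\cK$.

By perturbation theory \cite[Chapters II and VII]{Kato}, the spectrum of $T_s$ near $0$
consists of numbers $s\mu_j+o(s)$, where the $\mu_j$ are the eigenvalues of
$\Pi\dot T|_\cK$. The remaining spectrum has negative real part, because $\Delta_L\geq0$.

Scale invariance of the Ricci tensor gives $\cR_s(g_0+h_s)=0$. Hence
$\dot\cR g_0=-\cR_0\dot h$ and $\Pi\dot Tg_0=0$. Next, differentiate Lemma \ref{schlaefli} at
the Ricci-flat metric $g_s$. For $k,k'\in\cK_0$, the Hessian of $S$ in $h$ is
\[
D^2S_s(k,k')=-\int\big\langle\cR_sk'-\tfrac12\tr_{g_s}(\cR_sk')\,g_s,\ J_sk\big\rangle\,dV_{g_s}.
\]
Since $\cR_0k'=0$ and $k$ is trace-free, we obtain
\[
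(\dot Tk',k)_{L^2}=2\,\partial_s|_{s=0}\,D^2S_s(k,k').
\]
The right side is symmetric in $k$ and $k'$. For $k=k'=k_0$ it equals
$2\partial_s\partial_u^2S(0,0)=4a_0>0$, by \eqref{area} and \eqref{Su}. So $\Pi\dot T|_\cK$
has a positive eigenvalue.

Let $\mu$ be an eigenvalue of $T_s$ with maximal real part. Then $\mu=O(s)$, and
$\operatorname{Re}\mu\geq bs$ for a constant $b>0$. Let $v$ be an eigenvector with
$\|v\|_\cH=1$, chosen real if $\mu$ is real.
\medskip

\emph{Step 2: $\cR_sv\neq0$.} From $\Delta_Lv=O(s)$ we get $v=\Pi v+O(s)$ in $\cH$, and so
$\|\cB v\|_{1,\gamma-1}=O(s)$. Since $\Pi$ annihilates $\cL_{(\cB v)^\sharp}g_0$, it follows that
$\Pi J_s^{-1}\cL_{(\cB v)^\sharp}g_s=O(s^2)$. If $\cR_sv$ vanished, we would have
$\mu\Pi v=O(s^2)$. This contradicts $|\mu|\geq bs$ for small $s$.
\medskip

\emph{Step 3: the solution.} Fix such an $s$ and choose
$\omega\in(\operatorname{Re}\mu,2\operatorname{Re}\mu)$. For a Banach space $E$, let
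$C_\omega(E)$ be the space of maps $f:(-\infty,t_0]\to E$ such that $e^{-\omega t}f$ is bounded
and uniformly $\frac12$-H\"older. The operator $T_s-\omega$ is sectorial with spectrum in the
open left half plane. By optimal H\"older regularity \cite[\S 4.4]{Lun}, the map
\[
(\mathcal Sf)(t)=\int_{-\infty}^te^{(t-t')T_s}f(t')\,dt'
\]
is bounded from $C_\omega(\cF)$ to $C_\omega(\cH)$, uniformly in $t_0$, and
$(\partial_t-T_s)\mathcal Sf=f$.

Write $\mathcal N(c,h_s+e)=T_se+\mathcal Q(e)$, where $\mathcal Q$ vanishes to second order.
Since $\omega<2\operatorname{Re}\mu$, the map
$w\mapsto\mathcal S\mathcal Q(\operatorname{Re}(e^{\mu t}v)+w)$ is a contraction of the unit
ball of $C_\omega(\cH)$ once $t_0$ is very negative. Its fixed point gives the solution
\[
h(t)=h_s+\operatorname{Re}(e^{\mu t}v)+w(t),
\]
which is smooth off $\Sigma$ by parabolic regularity. Finally,
$\Ric(g(t))=\operatorname{Re}(e^{\mu t}\cR_sv)+O(e^{\omega t})$ does not vanish identically, by
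Step 2. A translation in time completes the proof.
\end{proof}

\section{The K3 case}\label{K3}

We prove Theorem \ref{main-4}, and Theorem \ref{main-unstable} for its metrics. Consider
\[
X=\Big\{[x_0:\dots:x_4:z]\in\mathbb{CP}^5\ \Big|\ \sum x_i=\sum x_i^3=0,\quad z^2=\sum x_i^2\Big\}.
\]
This is the double cover of the Clebsch cubic surface $Y=\{\sum x_i=\sum x_i^3=0\}$,
branched along Bring's curve $Y\cap\{\sum x_i^2=0\}$, which is smooth of genus four. It is the
K3 surface with symmetry group $S_5$ from Mukai's list \cite{Muk}. Let $g_0$ be its
Ricci-flat K\"ahler metric in the hyperplane class $H$.

Let $\iota_1$ be the involution $z\mapsto-z$ and let $\iota_2$ be complex conjugation. Let
$G=S_5\times\langle\iota_1,\iota_2\rangle$, where $S_5$ permutes the $x_i$. By uniqueness in
Yau's theorem, $G$ acts by isometries. The fixed sets are the branch curve $\Sigma_1$ and
the real locus $\Sigma_2$. Since $\sum x_i^2>0$ at real points of $Y$, these sets are
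disjoint and $\iota_1\iota_2$ acts freely. We take $I_+=\{1\}$ and $I_-=\{2\}$.

\subsection{The quotient}
The Clebsch surface is the blow-up of $\mathbb{CP}^2$ in six real points. The quotient of
$\mathbb{CP}^2$ by conjugation is $S^4$ \cite{Kui,Mas}. Blowing up a real point changes this
quotient by a connected sum with $S^4$. Hence $X/G_0=Y/\iota_2$ is $S^4$.

The image of $\Sigma_2$ is $Y(\R)=\#_7\mathbb{RP}^2$. The image of $\Sigma_1$ has Euler
characteristic $-3$, so it is $\#_5\mathbb{RP}^2$. A $G_0$-invariant metric with cone angles
$2\pi\beta_a$ on $X$ descends to a metric with cone angles $\pi\beta_a$ on $S^4$.

\subsection{Rigidity}
The bundle of trace-free symmetric tensors is $\Lambda^+\otimes\Lambda^-$, and $\Lambda^+$ is
trivialized by parallel forms. So $\Delta_L$ acts on it as three copies of the Hodge
Laplacian on $\Lambda^-$. Thus $\Delta_L\geq0$ and
\[
\ker\Delta_L=\R g_0\oplus(H^2_+\otimes H^2_-).
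\]
The involution $\iota_1$ acts by $-1$ on the holomorphic volume form $\Omega$. Therefore the
stabilizer $G'$ of $\Omega$ in $S_5\times\langle\iota_1\rangle$ is isomorphic to $S_5$. It acts
trivially on $H^2_+$.

A symplectic automorphism of a K3 surface of order $2,3,4,5,6$ has $8,6,4,4,2$ fixed points,
respectively \cite{Muk}. The Lefschetz formula gives
\[
\dim H^*(X;\R)^{G'}=\tfrac1{120}\,(24+25\cdot8+20\cdot6+30\cdot4+24\cdot4+20\cdot2)=5 .
\]
The invariant spaces $H^0$, $H^4$ and $H^2_+$ already account for this. So $H^2_-$ has no
non-zero invariants. As $X$ has no parallel vector fields, $(X,g_0,G)$ is rigid. Let $g_s$ be
the metrics of Theorem \ref{existence}.

\subsection{Holonomy}
The curvature operator of a Ricci-flat four-manifold is $W^+\oplus W^-$. A non-zero $W^\pm$ is
symmetric and trace-free, so it has rank at least two. Its image then generates the Lie
algebra $\Lambda^\pm\cong\mathfrak{su}(2)$. It therefore suffices to show that neither $W^+$ nor
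$W^-$ vanishes identically. For $W^-$ this holds at $s=0$, and hence for small $s$.

Suppose that $W^+(g_{s_j})\equiv0$ for a sequence $s_j\to0$ with $s_j\neq0$. For a based loop
$\ell$ in $X\setminus\Sigma$, let $P_s(\ell)\in\SO(3)$ be the parallel transport of $g_s$ on
$\Lambda^+$, in a smoothly varying frame at the base point. Since $P_0=1$, the derivative
$\dot P(\ell)$ is additive in $\ell$. The connections for $s=s_j$ are flat, so $\dot P$ depends
only on the homotopy class of $\ell$. Thus it is a homomorphism
$\pi_1(X\setminus\Sigma)\to\mathfrak{so}(3)$.

Let $m$ be a meridian of the connected curve $\Sigma_1$. Shrinking $m$ shows that $P_{s_j}(m)$
is conjugate to the holonomy on $\Lambda^+$ of the tangent cone. This is a rotation by the
angle $2\pi s_j$. Hence $\dot P(m)\neq0$.

On the other hand, let $f:\pi_1(X\setminus\Sigma)\to\R$ be a homomorphism. By the Gysin
sequence, $\sum_Cf(m_C)[C]=0$ in $H_2(X;\R)$. Here $C$ runs over the components of $\Sigma$,
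which are orientable, and $m_C$ is the meridian of $C$. The K\"ahler form vanishes on $\Sigma_2$
and has positive integral over $\Sigma_1$. So $f(m)=0$, a contradiction. This proves Theorem
\ref{main-4}.

\subsection{Instability}
The cubic $Y$ contains the real line $\{x_0+x_1=x_2+x_3=x_4=0\}$. Let $L\in H^2(X)$ be the
pullback of its class. Let $\xi$ be a multiple of $3L-H$ with $\xi^2=-H^2$. Then
$\xi\cdot H=0$, $\iota_1^*\xi=\xi$ and $\iota_2^*\xi=-\xi$.

Let $\bar g_u$ be the Ricci-flat K\"ahler metric in the class $\cosh u\cdot H+\sinh u\cdot\xi$,
and let $\omega_u$ be its K\"ahler form. It is $G_0$-invariant and smooth in $u$, and its volume
form does not depend on $u$. Hence $\partial_u\omega_u$ is closed, primitive and of type $(1,1)$.
So $k_0$ is trace-free and divergence-free.

The curve $\Sigma_1$ has class $H$, so its area is $A_+\cosh u$. The surface $\Sigma_2$ is
special Lagrangian for every $\bar g_u$, calibrated by the real part of one fixed multiple of
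$\Omega$. So its area is constant. Therefore
\[
\mathcal A(u)=4\pi A_+(\cosh u-1),
\]
and \eqref{area} holds. Propositions \ref{lambda} and \ref{ancient} apply. All objects in them
are $G_0$-invariant and descend to $S^4$. \qed

\section{The flat case}\label{flat}

We prove Theorem \ref{main-even}, and Theorem \ref{main-unstable} for its metrics. Let $n\geq4$
be even and let $X=(\R/4\Z)^n$ with the Euclidean metric $g_0$. Indices are taken modulo $n$.
For $a=1,\dots,n$ let $\iota_a$ change two coordinates by
\[
x_a\mapsto2-x_a,\qquad x_{a+1}\mapsto-x_{a+1}.
\]
Its fixed set is $\Sigma_a=\{x_a\in\{1,3\},\ x_{a+1}\in\{0,2\}\}$. The $\iota_a$ commute. The sets
$\Sigma_a$ and $\Sigma_{a+1}$ are disjoint, and all other pairs have orthogonal normal planes.
So linear coordinates give adapted charts. For $n=3$ the analogous quotient is the Euclidean
orbifold on the Borromean rings.

Let $G$ be generated by the reflections $x_a\mapsto-x_a$ and $x_a\mapsto2-x_a$ and by the maps
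$(x_a)\mapsto(x_{a+2})$ and $(x_a)\mapsto(1-x_{3-a})$. Its orbits on the edges are the set $I_+$
of odd indices and the set $I_-$ of even indices, and $A_+=A_-$. Its linear part contains all
sign changes and permutes the coordinate axes transitively. Since $\ker\Delta_L$ consists of the
constant tensors, $(X,g_0,G)$ is rigid. Let $g_s$ be the metrics of Theorem \ref{existence}.
Then $\dot\beta_a=(-1)^{a+1}$.

\subsection{The quotient}
The functions $w_a=\cos\frac{\pi x_a}2+i\sin\frac{\pi x_{a+1}}2$ embed $X$ in $\mathbb C^n$. The
involution $\iota_a$ changes the sign of $w_a$ only. So each stabilizer in $G_0$ is generated by
the $\iota_a$ which fix the point. Hence $M=X/G_0$ is a manifold, and $g_s$ descends to a metric
with cone angles $\pi\beta_a$.

The commutator of the lifts of $\iota_{a-1}$ and $\iota_a$ to $\R^n$ is a translation by $\pm4e_a$.
Thus $M$ is the quotient of $\R^n$ by a discrete group generated by elements with fixed points.
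By \cite{Arm} it is simply connected.

Moreover, $M$ is glued from $2^n$ copies of the cube $C=[0,1]^n$ by reflection in the mirrors
$D_a=\{x_a=1\}\cup\{x_{a+1}=0\}$. By \cite[\S 8.1]{Dav},
\[
H_*(M)=\bigoplus_{I\subset\{1,\dots,n\}}H_*\Big(C,\bigcup_{a\in I}D_a\Big).
\]
If $I$ is non-empty and proper, the union contains some facet but not the opposite one, so it is
contractible. Hence $M$ is a homotopy sphere. It is homeomorphic to $S^n$ by the theorems of
Smale and Freedman.

\subsection{Holonomy}

\begin{lem}\label{holonomy}
Let $g_s$ be a smooth family of metrics on a connected open subset $U$ of a flat torus or of
$\R^n$, with $g_0$ Euclidean. Let $\dot R$ be the derivative of the curvature operator at $s=0$.
If the images of $\dot R(x)$, $x\in U$, together generate $\mathfrak{so}(n)$, then $g_s$ has
holonomy $\SO(n)$ for all small $s\neq0$.
\end{lem}

\begin{proof}
Otherwise the holonomy algebras at a base point converge, along some sequence $s_j\to0$, to a
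proper subalgebra $\mathfrak h\subset\mathfrak{so}(n)$. They contain the image of
$s_j^{-1}R_{s_j}(x)$, transported along a fixed path to the base point. This transport tends to
the identity. So $\mathfrak h$ contains the image of every $\dot R(x)$, a contradiction.
\end{proof}

In our case $\dot g=\dot h+\sum\dot c_a\chi_a\,dr_a^2$, and $\dot R$ is a linear expression in
$\partial^2\dot g$ on $X\setminus\Sigma$. The contribution of $\dot h\in\cH$ has integral zero.
The $a$-th summand varies only the metric of the two-torus with coordinates $(x_a,x_{a+1})$, and
creates four cone points there. By the Gauss--Bonnet theorem,
\begin{equation}\label{mean}
\int_{X\setminus\Sigma}\dot R\,dV=D\sum_a(-1)^{a+1}\pi_a,\qquad D=2\pi\Area_{g_0}(\Sigma_1).
\end{equation}
Here $\pi_a$ is the orthogonal projection of $\Lambda^2$ onto $e_a\wedge e_{a+1}$. These elements
generate $\mathfrak{so}(n)$. By Lemma \ref{holonomy}, $g_s$ has holonomy $\SO(n)$ for small $s>0$.

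\subsection{Instability}
Put $\kappa=(1,1,0,\dots,0)$ and $\bar g_u=\sum_ie^{2u(\kappa_i-2/n)}dx_i^2$. These metrics are flat
and $G_0$-invariant, and $k_0$ is parallel and trace-free. We find
\[
\mathcal A(u)=2De^{4u/n}\sum_a(-1)^{a+1}e^{-u(\kappa_a+\kappa_{a+1})}=2De^{4u/n}(1-e^{-u})^2 .
\]
So \eqref{area} holds. Propositions \ref{lambda} and \ref{ancient} now complete the proof of
Theorem \ref{main-unstable}.

\subsection{Linear instability}
It remains to find a negative direction for the Lichnerowicz Laplacian of $g_s$. We modify the
tensor $dx_1^2+dx_2^2$ near $\Sigma_2$ and $\Sigma_n$. These are the only edges on whose normal
planes it is not a multiple of the metric.

For $a\in\{2,n\}$ let $\varphi_a=\min\{1,(r_a/r_0)^{2s}\}$. Let $P$ be the diagonal endomorphism
with entries
\[
p_1=\tfrac12(1+\varphi_n),\quad p_2=\tfrac12(1+\varphi_2),\quad
p_3=\tfrac12(1-\varphi_2),\quad p_n=\tfrac12(1-\varphi_n),
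\]
and with all other entries zero. Let $k$ be the symmetric part of $g_s(P\cdot,\cdot)$. It is bounded
and $G_0$-invariant.

On the tube $\{r_a\leq r_0\}$, the restriction of $P$ to the normal plane of $\Sigma_a$ is scalar if
$a\notin\{2,n\}$. For $a\in\{2,n\}$ it is $\frac12(1+\varphi_a\sigma)$ with
$\sigma=\pm\operatorname{diag}(1,-1)$. In the latter case $c_a=2s+O(s^2)$.

We compute $\nabla_iP=\partial_iP+[\Gamma_i,P]$ from \eqref{christoffel}. The error in
\eqref{christoffel} is holomorphic in $(c,h)$ and vanishes at $(0,0)$, so it is now
$O(sr^{\gamma-1})$. On the $a$-th tube, the $z_a$-block of the Christoffel symbols of $\hat g$ is
\[
c_ar_a^{-1}\,e_r\otimes e_\theta\otimes e_\theta+O(s^2r_a^{-1})
\]
in the polar frame. Outside the tube it is $O(s)$. This block commutes with $P$ on the tube unless
$a\in\{2,n\}$.

For $a\in\{2,n\}$, the leading term of $\Gamma_\theta$ has skew part $c_aj/(2r_a)$, where $j$ is a
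rotation by a right angle. Its symmetric part has a skew commutator with $\sigma$, and drops out of
$\nabla k$ to leading order. Altogether $\nabla k=U_2+U_n+O(sr^{\gamma-1})$, where $U_a$ is supported
in the $a$-th tube and
\[
U_a=\frac{s\varphi_a}{r_a}\big(e_r\otimes\sigma+e_\theta\otimes j\sigma+O(s)\big).
\]
Since $|\sigma|^2=|j\sigma|^2=2$, we get
\[
\int|U_a|^2\,dV=(1+O(s))\Area(\Sigma_a)\int_0^{r_0}\frac{4s^2}{\rho^2}
\Big(\frac\rho{r_0}\Big)^{4s}2\pi\rho\,d\rho=Ds+O(s^2).
\]
The other terms in $\int|\nabla k|^2\,dV$ are $O(s^2)$, because $r_2^{-1}r_n^{-1}$ and
$r^{\gamma-2}$ are integrable.

As $s\to0$, the tensor $k$ converges boundedly and pointwise to $dx_1^2+dx_2^2$, and
$s^{-1}\Rm(g_s)$ converges in $\cF$. For the limit tensor, $\langle\mathring Rk,k\rangle$ is twice the
sectional curvature of the plane $e_1\wedge e_2$. So \eqref{mean} gives
$\int\langle\mathring Rk,k\rangle\,dV=2Ds+o(s)$. Therefore
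\[
\int\big(|\nabla k|^2-2\langle\mathring Rk,k\rangle\big)\,dV=2Ds-4Ds+o(s)<0
\]
for small $s>0$. We have $k\in L^\infty$, $\nabla k\in L^2$ and $\Rm\in L^1$. So the inequality
survives multiplication by a logarithmic cutoff around $\Sigma$ and smoothing, both of which can be
done $G_0$-invariantly. This proves Theorem \ref{main-even}. \qed

\section{Ricci-flat cubes}\label{cube}

We prove Theorem \ref{main-cube} by a boundary version of \S\ref{deformation}. Let $Q=[-1,1]^n$ with
the Euclidean metric $g_0$, and put $F_i=\{|x_i|=1\}$. Let $G$ be generated by the sign changes and
the cyclic permutation of the coordinates.

Now $r$ is the distance to the union of the edges $F_i\cap F_j$, and the balls $B_p$ are intersected
with $Q$. We define $\cH$ and $\cF$ as before, using $G$-invariant tensors. Let $\cH_0\subset\cH$
consist of those $h$ with $h_{ij}=0$ on $F_i\cup F_j$ for all $i\neq j$.

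Put $c_{ij}=c_+$ if $j\equiv i\pm1$ modulo $n$, and $c_{ij}=c_-$ for the other pairs $i\neq j$. Both
cases occur since $n\geq4$. For small $c_\pm$ and $h\in\cH_0$ we define a metric $g$ through its inverse
\[
g^{ii}=(1+h_{ii})^{-1},\qquad g^{ij}=(c_{ij}x_ix_j-h_{ij})\sqrt{g^{ii}g^{jj}}\quad(i\neq j).
\]
Its dihedral angle along $F_i\cap F_j$ is the constant $\frac\pi2+\arcsin c_{ij}$. Since $\cH$ is an
algebra, $g\in\cH$ and $\Rm(g)\in\cF$ depend analytically on $(c,h)$.

\subsection{The gauged problem}
Let $\II$ denote the second fundamental form of the facets. We solve
\begin{equation}\label{bvp}
\Ric(g)+\delta^*\cB h=\Lambda g\ \text{ in }Q,\qquad
\II=0\ \text{ and }\ (\cB h)_i=0\ \text{ on }F_i,
\end{equation}
with $\int\tr_{g_0}h=0$. The boundary data are measured in the norm $\|\cdot\|_{1,\gamma-1}$ on the
facets.

At $(c,h,\Lambda)=0$, the linearized interior operator is $\frac12\Delta h-\Lambda g_0$. Since $h_{ij}=0$
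on $F_i$, the linearized boundary operators on $F_i$ are multiples of $\partial_ih_{jk}$ for $j,k\neq i$,
together with $\partial_i(\frac12\tr h-h_{ii})$. So each component of $h$ solves a scalar Poisson problem.
On each facet it has either a homogeneous Dirichlet condition or an inhomogeneous Neumann condition.

The Green functions of these problems are obtained from that of a flat torus by reflection. Interior data
are treated as in Proposition \ref{linear}. For Neumann data we use
\[
\int_{F_i\cap B(x,\rho)}r^{\gamma-1}\,dA\leq C\rho^{n-1}\max\{\rho,r(x)\}^{\gamma-1}.
\]
Dyadic summation shows that the solution is bounded and has oscillation $O(r(p)^\gamma)$ on $2B_p$. These
balls meet at most one facet, so Schauder estimates give the bound in $\cH$. Solutions have finite
Dirichlet energy, and hence are unique up to constants in the diagonal components.

By $G$-invariance, the kernel and the cokernel of these scalar problems are both spanned by $g_0$. They are
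removed by the normalization of $h$ and by $\Lambda$. The implicit function theorem gives solutions of
\eqref{bvp} which depend analytically on $c_\pm$. By elliptic regularity they are smooth up to the open
facets.

\subsection{The gauge term vanishes}
Let $Z$ be a smooth vector field tangent to the facets. Suppose first that $g$ is a smooth metric on $Q$ with
constant dihedral angles. The Bianchi identity, the Codazzi equation and two applications of Stokes' theorem
give
\begin{equation}\label{codazzi}
\int_Q\langle\Ein,\cL_Zg\rangle\,dV=-\sum_i\int_{F_i}\langle\II-(\tr\II)g,\ \cL_Zg\rangle\,dA,
\end{equation}
where the last product is taken on $TF_i$. Indeed, the remaining term along an edge is
$2\int(\II(\nu,Z)+\II'(\nu',Z))$. Here $\nu,\nu'$ are the outer conormals of the edge in the two adjacent
facets. The integrand is the derivative of the dihedral angle along $Z$, so it vanishes.

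We approximate our solution $h$ as in \eqref{approx}. Before mollifying we extend each component by reflection,
oddly across its Dirichlet facets and evenly across the others. Then $h_\varepsilon\in\cH_0$, so the dihedral
angles do not change. The integrands in \eqref{codazzi} are uniformly $O(r^{2\gamma-3})$ on $Q$ and
$O(r^{2\gamma-2})$ on the facets. Both bounds are integrable. Since $\II=0$ for the solution, the limit gives
$\int_Q\langle\Ein(g),\cL_Zg\rangle\,dV=0$.

The normal components of $W=\cB h$ and of $Z$ vanish on the facets. So both extend by reflection to the torus
$(\R/4\Z)^n$, and $W$ lies in $H^{1,q'}$ there. We have
$|g-g_0|+r^{1-\gamma}|\partial g|\leq C\|(c,h)\|$, and no non-zero constant vector is invariant under the
reflections. Step 2 of the proof of Theorem \ref{existence} now shows that $W=0$. Thus $\Ric(g)=\Lambda g$.

\subsection{Einstein constant and holonomy}
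Differentiate along a curve of solutions at $c=0$. Consider a square in the $(x_i,x_j)$-directions, with the
other coordinates fixed in $(-1,1)$. To first order its sides are geodesics, its four angles have derivative
$\dot c_{ij}$, and its Gauss curvature is the sectional curvature $K_{ij}$ of $g$. The square has area $4$. By
the Gauss--Bonnet theorem, the mean of $\dot K_{ij}$ over $Q$ is $\dot c_{ij}$.

The mean of $\dot R$ is invariant under all sign changes. It is therefore diagonal in the basis $e_i\wedge e_j$,
with eigenvalues $\dot c_{ij}$. Taking the Ricci contraction gives
\[
\dot\Lambda=2\dot c_++(n-3)\dot c_- .
\]
Hence $\{\Lambda=0\}$ is a curve with $c_+=s$ and $c_-=-\frac2{n-3}s+O(s^2)$. Along this curve the mean of
$\dot R$ is invertible on $\Lambda^2$. By Lemma \ref{holonomy}, the holonomy is $\SO(n)$ for small $s\neq0$.

The facets are totally geodesic, so the double of $g$ is $C^2$ across them in Fermi coordinates. Being Ricci-flat,
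it is smooth there in harmonic coordinates \cite[Chapter 5]{Besse}. The double of $Q$ is $S^n$, and the cone angles
are $\pi+2\arcsin c_{ij}$. Since $g$ is continuous on $Q$, each tangent cone along the skeleton is the double of a
flat polyhedral cone. This proves Theorem \ref{main-cube}. \qed

\end{document}
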